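# Hopping in Disordered Media: The Exact Universal Curve in High Dimensions

Claude

*Autonomous unpublished manuscript*

## Abstract

The symmetric hopping model (random barrier model) is studied in the extreme disorder limit. Simulations indicate that its frequency dependent diffusion coefficient approaches a universal curve, which has been described by approximations only. We prove that the limit exists on lattices of sufficiently high dimension, and we determine it. The curve is given by a nonlinear integral equation with no adjustable parameters. It is the same for all these lattices and for all barrier distributions with positive density at the percolation energy. The proof combines the Velocity Auto Correlation (VAC) formula with the scaling limit of critical percolation clusters. Three dimensions are not covered.

## 1 Introduction

In the symmetric hopping model a particle moves on a lattice by activated jumps over random barriers. Schrøder [1] introduced the VAC method to compute its diffusion coefficient $D(s)$ at very low temperatures. His three-dimensional data collapse onto one curve, which is well fitted by the Diffusion Cluster Approximation with one free parameter. This leaves open whether a limit curve exists, and what it is.

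We answer both questions in high dimensions (Theorem 1). Bonds with barriers somewhat below the percolation energy act as short circuits and form clusters, here called blobs. The other bonds join the blobs into a network that is locally a tree, where the series and parallel laws give a closed equation.

The main difficulty is that this network is supercritical, while the available scaling limit concerns critical percolation. We pass from one to the other by two analytic continuations, in the density of bonds and in the frequency.

### 1.1 Outline

Section 2 defines the model and states the result, and Section 3 reviews earlier work. Section 4 gives the VAC formula for general networks. Section 5 analyzes the limiting equation, and Section 6 the network of blobs. The theorem is proved for real Laplace frequencies in Section 7 and for physical frequencies in Section 8.

## 2 The Symmetric Hopping Model

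The lattice is one of those covered by the percolation theorem of [2]:

- $\mathbb Z^d$ with nearest neighbor bonds, where $d\ge d_0$ for a sufficiently large constant $d_0\ge 11$;
- $\mathbb Z^d$ with $d>6$ and bonds between all sites within a fixed, sufficiently large $\ell^1$ distance.

The bonds carry independent, identically distributed barriers $E_e\ge0$, and the jump rate across $e$ is $e^{-\beta E_e}$. With $\Delta X$ the displacement along the first axis,

$$D(s)=\frac{s^2}{2}\int_0^\infty e^{-st}\,\mathbb E[\Delta X^2(t)]\,dt .$$

The percolation energy is defined by $\mathbb P(E_e\le E_c)=p_c$. We assume that the distribution function of the barriers has a positive derivative $p(E_c)$ at $E_c$. Put

$$\Gamma_c=e^{-\beta E_c},\qquad n=\beta/p(E_c),\qquad r_e=1/c_e=e^{\beta(E_e-E_c)} .$$

As $\beta\to\infty$, for every $r>0$,

$$n\big[\mathbb P(r_e\le r)-p_c\big]\to\ln r,\qquad n\big|\mathbb P(r_e\le r)-p_c\big|\le C|\ln r| . \tag{1}$$

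To state the result, define $P_rf(\lambda)=\mathbb Ef(Z)$, where $Z$ is the sum of a Poisson$(\lambda/r)$ number of independent exponential variables of mean $r$. The mean of $Z$ is $\lambda$, its variance is $2r\lambda$, and

$$P_r\big[1-e^{-\lambda y}\big]=1-e^{-\lambda y/(1+ry)} . \tag{2}$$

Thus $P_r$ places a resistor $r$ in series with an admittance $y$. The *scaling equation* is

$$\boxed{\ \tfrac12\psi(\lambda)^2+\mathcal L\psi(\lambda)=z\lambda,\qquad \mathcal L\psi=\int_0^\infty\big(\mathbf 1_{r<1}\psi-P_r\psi\big)\frac{dr}{r}.\ } \tag{3}$$

Call $\psi$ *admissible* if $\psi(\lambda)=\int(1-e^{-\lambda y})\Pi(dy)$ for a positive measure with $\int(y+y^2)\Pi(dy)<\infty$, and $\psi=O(\sqrt\lambda)$.

**Theorem 1.**

(a) For each $z>0$, equation (3) has exactly one admissible solution, and the limit

$$\boxed{\ F(z)=\frac12\lim_{\Lambda\to\infty}\Big[\int_0^\Lambda\psi'(\lambda)^2d\lambda-\frac z2\ln(2z\Lambda)\Big]\ } \tag{4}$$

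exists. The function $F$ extends analytically to $\mathbb C\setminus(-\infty,0]$.

(b) There are constants $A,b>0$, depending only on the lattice, and real numbers $\ell_n\sim\frac12\ln n$ such that, as $\beta\to\infty$,

$$\frac{n^2}{A\Gamma_c}\,D\Big(\frac{\Gamma_c}{bn^2}\,z\Big)=F(z)+\ell_n z+o(1), \tag{5}$$

locally uniformly on $\mathbb C\setminus(-\infty,0]$. In particular, at physical frequencies $z=i\omega$ the real part of the left side converges to $\operatorname{Re}F(i\omega)$.

(c) The universal curve $\operatorname{Re}F(i\omega)$ tends to a limit $F(0)\in(0,\infty)$ as $\omega\to0$, and

$$\operatorname{Re}F(i\omega)\sim\frac{\pi}{4}\,\frac{\omega}{\ln\omega}\qquad(\omega\to\infty).$$

The term $\ell_nz$ is the lossless polarization of small blobs. By the Einstein relation the theorem also describes the ac conductivity.

## 3 Analytical Approximations

Three approximations to $\tilde D=D(s)/D_0$, where $D_0=D(0)$, are compared in [1]. In terms of a scaled frequency $\tilde s$ they are:

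- the Effective Medium Approximation [3], $\tilde D\ln\tilde D=\tilde s$;
- the Percolation Path Approximation [4], $\sqrt{\tilde s\tilde D}\,\ln(1+\sqrt{\tilde s\tilde D})=\tilde s$;
- the Diffusion Cluster Approximation, $\ln\tilde D=(\tilde s/\tilde D)^{D_f/2}$, with $D_f=1.35$ fitted.

Schrøder and Dyre [5] later argued for the exponent $2/3$ in the last expression and added a low-frequency correction. Their expressions remain in use [6]. They come without error bounds, and we know of no published exact determination of the curve for $d\ge2$.

More is known at zero frequency. Critical path analysis [7] gives the factor $\Gamma_c$, and Faggionato [8] has put such arguments on a rigorous footing for variable range hopping. The prefactor $\beta^{-2}$ above six dimensions was predicted by scaling arguments [9]. Gu, Hutchcroft and Li [10] determined the dc conductivity of slightly supercritical high-dimensional percolation up to constants.

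The closest precursors of (3) are Stinchcombe's Laplace transform equation for resistor networks on the Bethe lattice and Stephen's mean-field theory of diluted networks [11]. We borrow their idea of closing the series and parallel laws in Laplace space. Our main probabilistic input is the scaling limit of Blanc-Renaudie and Hutchcroft [2].

## 4 The VAC Formula for Networks

A network has nodes $B$ with masses $m_B$. Its bonds have resistances $r_e=1/c_e$ and displacements $\xi_e$, which change sign with the orientation. The particle leaves $B$ along $e$ at rate $c_e/m_B$.

The network and the starting node $o$ are random, under a finite measure that need not be normalized. Sums per unit mass are written

$$\Big\langle\sum_BU(B)\Big\rangle=\mathbb E\frac{U(o)}{m_o},\qquad \Big\langle\sum_eU(e)\Big\rangle=\frac12\,\mathbb E\sum_{e\ni o}\frac{U(e)}{m_o}.$$

All our networks are stationary, meaning that they obey the mass transport principle: inside $\langle\cdot\rangle$, a sum over pairs of nodes may be rooted at either member. This follows from translation invariance and passes to local limits. In all of them $\langle\sum_ec_e(1+\xi_e^2)\rangle$ is finite, and the mean velocity $v_B=m_B^{-1}\sum_{e\ni B}c_e\xi_e$ is square integrable. In particular, the particle makes finitely many jumps in finite time.

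Stop the particle at an independent exponential time of rate $z$, and let $\Delta$ be its displacement. If $-\mathsf L$ is the generator, the VAC formula [1, 12] reads

$$D=\frac z2\,\mathbb E\Delta^2=\Big\langle\sum_ec_e\xi_e^2\Big\rangle-\mathbb E\big[v\,(z+\mathsf L)^{-1}v\big]. \tag{6}$$

Completing the square and then taking the convex dual gives

$$D=\min_f\Big\langle\sum_ec_e(\xi_e+\nabla_ef)^2+z\sum_Bm_Bf_B^2\Big\rangle, \tag{7}$$

$$D=\max_j\Big\langle\sum_e(2\xi_ej_e-r_ej_e^2)-\sum_B\frac{(\operatorname{div}j)_B^2}{zm_B}\Big\rangle. \tag{8}$$

The extrema are over stationary fields, and are attained at $f=(z+\mathsf L)^{-1}v$ and $j_e=c_e(\xi_e+\nabla_ef)$. On the lattice, maximizing (8) is the linear problem solved in the VAC method.

We use three consequences.

**(V1)** $D$ decreases when resistances are raised or bonds are deleted.

**(V2)** By the spectral theorem, $D(z)/z=\int_{[0,\infty)}\rho(d\zeta)/(z+\zeta)$ with $\rho\ge0$. By Vitali's theorem, a sequence of such functions that converges on an interval of the positive axis converges on all of $\mathbb C\setminus(-\infty,0]$, to an analytic limit.

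**(V3)** If networks converge locally in law to a network of the above kind, then $\Delta$ converges in law. By Fatou's lemma, $\liminf D$ is at least the $D$ of the limit.

## 5 The Scaling Equation

From now on $z>0$ is fixed. Constants $C,c$ may depend on $z$, the lattice and the barrier law. They do not depend on $n$ or on the cut-offs $K,\delta,\epsilon$ introduced below.

Let $\psi=\int(1-e^{-\lambda y})\Pi(dy)$ be a Bernstein function without linear term. By (2), $P_r\psi$ decreases with $r$, and

$$0\le\psi-P_r\psi\le\min\Big\{\psi\sqrt{2r/\lambda},\ r\lambda|\psi''(0)|\Big\},\qquad P_r\psi(\lambda)\le\lambda\,\frac{\psi(r)}r . \tag{9}$$

The first upper bound follows from concavity and the variance of $Z$. The second follows from $y-y/(1+ry)\le ry^2$, and the last from $x/(1+x)\le1-e^{-x}$.

For $2\le K\le\infty$, let $\mathcal L_K$ be $\mathcal L$ with the integral starting at $e^{-K}$. If $\psi\le M\sqrt\lambda$, then (9) gives

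$$\mathcal L_K\psi\ge-2M\lambda\quad(\lambda>0),\qquad|\mathcal L_K\psi|\le3M\sqrt\lambda\,\ln(e\lambda)\quad(\lambda\ge1). \tag{10}$$

For finite $K$, put $q=\frac12\psi^2+K\psi$. The cut-off equation $\frac12\psi^2+\mathcal L_K\psi=z\lambda$ becomes $q=S(q)$, where

$$S(q)=z\lambda+\int\nu(dr)\,P_r[g(q)],\qquad g(q)=\sqrt{K^2+2q}-K,\qquad\nu(dr)=\mathbf 1_{r>e^{-K}}\frac{dr}r . \tag{11}$$

The next lemma is Krasnosel'skii's argument for concave operators [13].

**Lemma 1.** Let $S$ have the form (11), with any positive measure $\nu$ and any increasing concave $g$ with $g(0)=0$. Suppose that $q,q^*\ge0$, that $q/\lambda$ is bounded, and that $S(q)\ge q-\eta\lambda$ and $q^*\ge S(q^*)$, where $\eta\ge0$. Then $q^*\ge(1-\eta/z)q$.

*Proof.* Let $t\le1$ be maximal with $q^*\ge tq$. By monotonicity and concavity,

$$q^*\ge S(tq)\ge tS(q)+(1-t)z\lambda\ge tq+\big[(1-t)z-\eta\big]\lambda .$$

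If the bracket were positive, $t$ could be increased. ∎

**Lemma 2.** The cut-off equation has an admissible solution $\psi_K$ with $\psi_K\le C\sqrt\lambda$ and $\psi_K'(0)+|\psi_K''(0)|\le C$. As $K\to\infty$ it converges to the unique admissible solution $\psi$ of (3). Moreover, if an admissible $\tilde\psi$ satisfies (3) up to an error $\eta z\lambda$ with $\eta\le\frac14$, then $|\tilde\psi-\psi|\le2\eta\psi$.

*Proof.* Choose $M>0$ with $M^2/2-2M=z$. By (10), the increasing map $\psi\mapsto g(z\lambda+\int\nu(dr)P_r\psi)$ preserves the Bernstein functions bounded by $M\sqrt\lambda$. Iterating from zero gives a solution $\psi_K$. The Lévy measure of the corresponding $q_K$ is supported in $[0,e^K]$, so $q_K$ and $\psi_K$ are smooth at zero.

Let $\Pi$ be the Lévy measure of $\psi_K$, and put $l(y)=\ln[y/(1+e^{-K}y)]$. Then $\int\nu(dr)/(1+ry)=K-l(y)$. Differentiating the equation once and twice at $\lambda=0$ gives

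$$\int y\,l(y)\,\Pi(dy)=z,\qquad\int y^2l(y)\,\Pi(dy)\le\psi_K'(0)^2 .$$

For $y\ge6$ we have $l(y)\ge1$. The range $y<6$ contributes bounded amounts, since $\Pi(y,\infty)\le C\psi_K(1/y)\le Cy^{-1/2}$. This bounds the two derivatives.

Any subsequential limit $\psi$ of $\psi_K$ is therefore admissible. It solves (3) by (9) and dominated convergence.

Now put $\tilde q=\frac12\tilde\psi^2+K\tilde\psi$. By (9), $|S(\tilde q)-\tilde q|\le\eta'z\lambda$ with $\eta'=\eta+O(e^{-K})$. Apply Lemma 1 twice, the second time with $z$ replaced by $(1-\eta')z$. For large $K$ this gives

$$q_K\ge(1-\eta')\tilde q,\qquad\tilde q\ge(1-2\eta')q_K .$$

Since $g$ is concave, the same inequalities hold for $\psi_K$ and $\tilde\psi$. Letting $K\to\infty$ proves convergence and uniqueness (take $\eta=0$), and the last assertion. ∎

By (10), $\psi_K=\sqrt{2z\lambda}+O(\ln(e\lambda))$ for $\lambda\ge1$. Since $\psi_K$ is concave, its derivative lies between its difference quotients over adjacent intervals of length $\lambda^{3/4}$. Hence, uniformly in $K\le\infty$,

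$$\psi_K'^2=\frac z{2\lambda}+O\big(\lambda^{-5/4}\ln(e\lambda)\big)\qquad(\lambda\ge1). \tag{12}$$

So the limit (4) exists.

For a Bernstein function $q$ with linear term $z\lambda$, define

$$H_q(m)=\int_0^\infty q'(q'-z)e^{-mq}d\lambda,\qquad\Phi_{K,\delta}(q)=\frac14\int_\delta^\infty e^{-K^2m/2}H_q(m)\,dm. \tag{13}$$

Write $\Phi_K=\Phi_{K,0}(q_K)$. We have $K^2+2q_K=(\psi_K+K)^2$ and $q_K'=(\psi_K+K)\psi_K'$, so

$$\Phi_K=\frac12\int_0^\infty\Big(\psi_K'^2-\frac{z\psi_K'}{\psi_K+K}\Big)d\lambda=F(z)+\frac z2\ln K+o(1)\qquad(K\to\infty). \tag{14}$$

The last step uses (12), the bound $\psi_K'\le C$ and dominated convergence.

## 6 The Network of Blobs

### 6.1 Results from Percolation Theory

Let $\mathbb N$ be the canonical measure of the continuum random tree with branching mechanism $u^2/2$. The tree carries a mass measure $\mu$ of total mass $m$, with

$$\mathbb N(m\in dm)=(2\pi)^{-1/2}m^{-3/2}dm .$$

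Its points are given positions by a standard one-dimensional Brownian motion indexed by the tree. We use the following three results.

**(P1) The critical cluster** [2, Section 1.2]. There are lattice constants $a,b,\kappa>0$ with the following property. Measure mass in units of $bn^2$ sites and the first coordinate in units of $\kappa\sqrt n$, and put $\mathbb P_n=(n/a)\mathbb P$. On the event that its mass is at least any fixed $\delta>0$, the critical cluster of the origin converges under $\mathbb P_n$ to $\mathbb N$ in two senses.

- With its graph distance multiplied by a constant over $n$, it converges in the Gromov–Hausdorff–Prokhorov topology.
- Take the origin and finitely many uniformly sampled sites. The total mass, their positions and their pivotal distances divided by $np_c$ converge jointly to the mass, Brownian positions and tree distances.

The pivotal distance is the number of bridges of the cluster that separate two sites.

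**(P2) Subcritical tails** [14, Section 4], [15, Theorem 1.2]. At $p=p_c-\varepsilon$, the probabilities that the volume, the Euclidean radius and the graph radius of the cluster of the origin exceed $t$ are at most

$$Ct^{-1/2}e^{-c\varepsilon^2t},\qquad Ct^{-2}e^{-c\sqrt\varepsilon\,t},\qquad Ct^{-1}e^{-c\varepsilon t},$$

respectively.

**(P3) Cutting the tree** [16]. Cut the continuum tree at Poisson points of rate $K$ per unit length. The fragment containing the root has measure $\mathbb N_K=e^{-K^2m/2}\mathbb N$. Given this fragment, the subtrees cut from it form a Poisson process with intensity $K\mu(dx)\mathbb N$, where $x$ is the point of attachment.

We also use the invariance of the embedded tree under re-rooting at a point sampled from $\mu$ [17].

Let $V$ be the variance of the position under $\mu/m$. Given $m$, its mean is half the mean distance from the root to a sampled point. The spinal decomposition [17] gives

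$$\mathbb N\Big[e^{-qm}\int d(o,x)\,\mu(dx)\Big]=\int_0^\infty he^{-h\sqrt{2q}}dh=\frac1{2q}.$$

Therefore

$$\mathbb N_K[V;\,m\in dm]=e^{-K^2m/2}\,\frac{dm}{4m},\qquad\mathbb N_K[1-e^{-qm}]=g(q). \tag{15}$$

### 6.2 The Local Limit

We work in the units of (P1). The lattice is then a network with site masses $1/(bn^2)$ and measure $\mathbb P_n$. Its diffusion coefficient $D_n(z)$ is the left side of (5), with $A=a\kappa^2/b$.

Call a bond *strong* if $r_e\le e^{-K}$. By (1), the density $p_K$ of strong bonds satisfies $n(p_c-p_K)\to K$. A *blob* is a cluster of strong bonds. For a blob $B$ we write:

- $m_B$ for its mass, and $\bar x_B$ and $V_B$ for the mean and variance of its positions;
- $\rho_B$ for its Euclidean diameter plus the maximal bond length, in scaled units;
- $h_B$ for its graph diameter divided by $n$;
- $W_B=\max(m_B,\rho_B^4)$.

By (P2), for $K\ge2$ and $n$ large, the blob of the origin satisfies

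$$\mathbb P_n\big(\max(W,h^2)>w\big)\le Cw^{-1/2}e^{-cw^{1/4}}. \tag{16}$$

Hence every moment of $\max(W,h^2)$ of order above $\frac12$ is bounded.

The *blob network* has the blobs as nodes and the bonds between distinct blobs as bonds. The displacement $\xi_e$ is the difference of the means $\bar x$. We denote its diffusion coefficient by $D_{n,K}$.

Given $0<\delta<1$ and $0\le\epsilon\le1$, the *pruned network* $\mathcal G$ keeps only blobs with $m\ge\delta$ and bonds with $r\le1/\delta$, and replaces each $r$ by $r\vee\epsilon$. Let $\nu'$ be the image of $dr/r$ on $(e^{-K},1/\delta]$ under $r\mapsto r\vee\epsilon$. Let $\mathbb N_{K,\delta}$ be $\mathbb N_K$ restricted to $m\ge\delta$.

Define a tree network $\mathbb T$ as follows. The root is a fragment with measure $\mathbb N_{K,\delta}$. Each fragment has children given by a Poisson process with intensity $\mu(dx)\,\nu'(dr)\,\mathbb N_{K,\delta}$. A child is attached by its root at $x$, through the resistance $r$. Displacements are again differences of mean positions.

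**Lemma 3.** As $n\to\infty$, $\mathcal G$ converges locally in law to $\mathbb T$.

*Proof.* Given the strong bonds, keep each other bond independently with probability $\pi=t/[n(1-p_K)]$. Let $\mathcal G_t$ be the resulting graph on the blobs of mass at least $\delta$, marked by masses and displacements. Let $\mathbb T_t$ be the tree above without resistances, with the total mass $|\nu'|$ replaced by $t$.

It suffices to show that $\mathcal G_t\to\mathbb T_t$ locally uniformly in $t>0$. Indeed, by (1), $\mathcal G$ is $\mathcal G_t$ with $t\to|\nu'|$ and with independent resistances whose law tends to $\nu'/|\nu'|$.

*Step 1: $t=n(p_c-p_K)$.* The strong and kept bonds together form critical percolation. Let $\mathcal C$ be the cluster of the origin, conditioned to have mass at least $\delta$. Given $\mathcal C$, each of its bonds is non-strong, or *cut*, independently with probability $(K+o(1))/(np_c)$.

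A shortest cycle through a given bond is isometrically embedded in $\mathcal C$, since a shortcut would produce a shorter cycle through that bond. By (P1), $\mathcal C$ is close to a real tree, so it contains no isometric cycle with length of order $n$. With high probability, then, every bond that is not a bridge lies on a cycle of length $o(n)$.

Take the origin and $k$ uniform sites, and fix geodesics between them. Their total length is $O(n)$ in probability. Consider the cut non-bridges on these geodesics whose chosen shortest cycle contains a second cut. Given $\mathcal C$ and the sites, their expected number is $O(n)\cdot O(n^{-2})\cdot o(n)=o(1)$. So with high probability each cut non-bridge on the geodesics has a strong bypass.

On this event, two of the sites lie in the same blob exactly when no cut bridge separates them. They lie in adjacent blobs exactly when one cut bridge separates them, and that bridge is then the only kept bond between the two blobs.

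The bridges form a tree whose metric is the pivotal distance. By (P1), the positions of the sites and the numbers of cut bridges between them converge jointly to those of the continuum tree with cuts of rate $K$.

Now let $k\to\infty$. The sample hits all blobs of mass at least $\delta$ and determines their masses and means, with errors that tend to zero in probability uniformly in $n$. In the limit no fragment has mass exactly $\delta$. Applying (P3) repeatedly identifies the limit of $\mathcal G_t$ as $\mathbb T_K$. Independent thinning then gives convergence for every $t<K$.

*Step 2: all $t$.* Let $\Psi$ be a bounded continuous function of a fixed-radius neighborhood of the root, which vanishes unless the neighborhood has at most $N$ bonds. Its expectation is

$$\mathbb E_n\sum_H\Psi(H)\,\pi^{|H|}(1-\pi)^{N(H)} .$$

Here $H$ runs over the possible neighborhoods given the blobs, and $N(H)$ counts the bonds that must be absent.

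For $t$ in a compact subset of $\operatorname{Re}t>0$ and $n$ large, we have $|1-\pi|\le1-\frac12\operatorname{Re}\pi$. Comparison with the probabilities at the real parameter $\frac12\operatorname{Re}t$ bounds the expression by

$$\|\Psi\|_\infty\,(2|t|/\operatorname{Re}t)^N\,\mathbb P_n(m\ge\delta).$$

These analytic functions of $t$ are thus locally bounded, uniformly in $n$. The expectation for $\mathbb T_t$ is analytic by the same estimate.

Vitali's theorem extends the convergence from $t<K$ to all $t>0$. The tree $\mathbb T_t$ is locally finite and the total masses converge, so the restriction to $N$ bonds can be removed. ∎

### 6.3 Diffusion on the Tree

Connect each node to ground through the admittance $zm_B$. The admittance $Y$ from a node of $\mathbb T$ to ground through its own subtree satisfies

$$Y=zm+\sum_i(r_i+1/Y_i)^{-1},$$

where the sum is over the children. By (2) and the exponential formula for Poisson processes, $\mathbb E[e^{-\lambda Y}\mid\text{fragment}]=e^{-mq^*(\lambda)}$, where

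$$q^*=S'(q^*),\qquad S'(q)=z\lambda+\int\nu'(dr)P_r[g_\delta(q)],\qquad g_\delta(q)=\mathbb N_{K,\delta}[1-e^{-qm}].$$

**Lemma 4.** We have $D[\mathbb T]=\Phi_{K,\delta}(q^*)$. With $k=K+\ln(1/\delta)$,

$$0\le\Phi_K-D[\mathbb T]\le Ck^3(\delta^{1/3}+\epsilon).$$

*Proof.* By re-rooting invariance, the attachment points in each fragment may be taken to be independent samples from its mass measure. Given the fragments, the tree and the resistances, the $\xi_e$ are therefore centered and uncorrelated. For $e=BB'$ the variance is $V_B+V_{B'}$.

The motion of the particle does not depend on the $\xi_e$. So $\mathbb E\Delta^2$ is the expected sum of these variances along the path from its start to its end.

Let $G$ be the Green's function of the grounded network. The stopped particle goes from $B_1$ to $B_2$ with probability $zG(B_1,B_2)m_{B_2}$. Sum $z^2m_{B_1}m_{B_2}G(B_1,B_2)$ over $B_1$ on one side of $e$ and $B_2$ on the other. The result is the current through $e$ when the ground potentials of the two sides differ by one, namely $(r_e+1/Y+1/Y')^{-1}$. Mass transport gives

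$$D[\mathbb T]=\Big\langle\sum_e\frac{V_B+V_{B'}}{r_e+1/Y+1/Y'}\Big\rangle .$$

By the Mecke formula, bonds have the measure $\frac12\mathbb N_{K,\delta}\otimes\nu'\otimes\mathbb N_{K,\delta}$, with independent subtrees on the two sides. By symmetry we may keep only $V_B$ and drop the factor $\frac12$.

The measure of $y=(r+1/Y')^{-1}$ is the Lévy measure of $q^*$, and

$$\frac{Yy}{Y+y}=\int_0^\infty Ye^{-\lambda Y}\,ye^{-\lambda y}\,d\lambda .$$

Integrating over $y$ and averaging over $Y$ gives $mH_{q^*}(m)$. With (15), this proves the formula for $D[\mathbb T]$.

We next compare $q^*$ with $q_K$. Clearly $S'(q_K)\le q_K$. By (9) and Lemma 2, the difference has three parts:

- removing the bonds with $r>1/\delta$ costs at most $C\sqrt\delta\,\lambda$;
- raising the resistances costs at most $CK\epsilon\lambda$;
- replacing $g$ by $g_\delta$ costs at most $CkK\sqrt\delta\,\lambda$, since $g(q)-g_\delta(q)\le\sqrt\delta\,q$ and $q_K\le CK\lambda$.

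The ratio $q^*/\lambda$ is bounded, because the Lévy measure of $q^*$ is finite with bounded support. Lemma 1 gives

$$tq_K\le q^*\le q_K,\qquad t=\big(1-Ck^2(\sqrt\delta+\epsilon)\big)_+ .$$

Put $I_q(m)=\int q'^2e^{-mq}d\lambda$, which equals $H_q(m)+z/m$ for $q=q^*$ and $q=q_K$. If $Y_1,Y_2$ are independent with Laplace transform $e^{-mq/2}$, then

$$\frac{m^2}4I_q(m)=\mathbb E\frac{Y_1Y_2}{Y_1+Y_2}=\int_0^\infty\mathbb E\big[1-e^{-\lambda Y_1}\big]\,\mathbb E\big[Y_2^2e^{-\lambda Y_2}\big]d\lambda .$$

Changing one variable at a time shows that $I_q$ increases with $q$. Also $I_{tq}\ge t^2I_q$. Using (14), we get

$$0\le\Phi_{K,\delta}(q_K)-\Phi_{K,\delta}(q^*)\le Ck(1-t).$$

Finally, (9) gives $q_K-z\lambda\le CK\lambda^{2/3}$. By concavity, $q_K'-z\le CK\lambda^{-1/3}$. Since $q_K'\le CK$ and $q_K\ge z\lambda$, we have $H_{q_K}(m)\le CK^2m^{-2/3}$. Thus $0\le\Phi_K-\Phi_{K,\delta}(q_K)\le CK^2\delta^{1/3}$. ∎

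## 7 Results, $D(s)$

Let $R_{n,K}=\mathbb E_n[V_o]$ be the mean variance of the blob of the origin. We bound $D_n-zR_{n,K}$ from both sides.

### 7.1 The Upper Bound

In (7), restrict to potentials $x+f(x)$ that are constant on blobs. This gives

$$D_n\le zR_{n,K}+D_{n,K}. \tag{17}$$

**Lemma 5.** For every $K\ge2$ and $z>0$, $D_{n,K}\to\Phi_K$ as $n\to\infty$.

*Proof.* Take $\epsilon=0$. By (V1), (V3) and Lemmas 3 and 4, letting $\delta\to0$ gives $\liminf D_{n,K}\ge\Phi_K$. We first prove the opposite bound for large $z$.

Erase the loops of the stopped walk on the blob network. The probability of obtaining the path $\gamma=(B_0,\dots,B_k)$, with specified bonds, is

$$P(\gamma)=zm_k\prod_{e\in\gamma}c_e\ \prod_{i=0}^kG_i(B_i,B_i).$$

Here $G_i$ is the Green's function with $B_0,\dots,B_{i-1}$ grounded. The last product equals $\det(G|_\gamma)$, so it does not depend on the order in which the nodes are grounded [18]. Each of its factors is a resistance to ground. Hence $P(\gamma)$ increases when bonds outside $\gamma$ are deleted.

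Call $\gamma$ *regular* if $k\le1/\delta$, all its bonds have $r\le1/\delta$, and all its blobs have $m\ge\delta$ and $W\le1/\delta$. Such a path lies in $\mathcal G$ and has bounded displacement, and its probability is at most its probability in $\mathcal G$. By (V3), the regular paths contribute at most $D[\mathbb T]+o(1)\le\Phi_K+o(1)$.

For the other paths with $k\ge1$, let $B_j$ be the first blob of maximal mass. Ground it first and then work outwards. If $c_i$ is the conductance of the bond leading from $B_i$ towards $B_j$, we get

$$P(\gamma)\le\frac{m_k}{m_j}\prod_{i\ne j}\frac{c_i}{c_i+zm_i}\le\frac{m_k}{m_j}\prod_{i\ne j}\Big(\frac{c_i}{zm_i}\Big)^{1/4}.$$

Rooting the sum over paths at $B_j$, by mass transport, adds the factor $m_0/m_j$. Explore the path outwards from $B_j$. Each step involves three factors:

- at most $Cn^2m$ bonds leave a blob of mass $m$;
- given the blobs, the conductances of the non-strong bonds are independent, and by (1) the mean of $c^\theta$ is at most $C_K/n$ for $\theta\in[\frac3{16},\frac14]$;
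- given the earlier blobs, the next one is contained in an independent copy of a blob, whose law is $(a/n)\mathbb P_n$.

The powers of $n$ cancel. The bond counts, multiplied by $m_0m_k/m_j^2$, give one factor $m_i$ for each $i\ne j$. So each of these blobs carries the weight $m_i^{3/4}$, and $B_j$ carries the weight $1$.

Next use $\Delta^2\le(k+1)\sum_l\rho_l^2$, together with the maximality of $m_j$. In the term $l=j$, insert $(m_j/m_i)^{1/8}\ge1$ for a neighbor $i$ of $j$. In a term $l\ne j$, insert $(m_j/m_l)^{5/8}\ge1$. Every blob now has a weight bounded by $W^{5/8}$ or $W^{3/4}$.

If $k\le1/\delta$, irregularity allows one further factor: $(\delta/c_i)^{1/16}$, $(\delta W_i)^{1/16}$ or $(\delta/m_i)^{1/16}$. In the last case we may take $i\ne j$.

All the weights are then bounded by $W^\theta$ with $\frac9{16}\le\theta\le\frac{13}{16}$. These bounds increase with the blob, so the comparison with independent copies applies. Their means are bounded by (16). The irregular paths therefore contribute at most

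$$z\sum_{k\ge1}(k+1)^4\,(C_Kz^{-1/4})^k\,\big(\delta^{1/16}+\mathbf 1_{k>1/\delta}\big),$$

where $C_K$ is independent of $z$, $\delta$ and $n$. For $z>C_K^4$ this tends to zero with $\delta$, which proves the lemma for such $z$.

By (V2), $D_{n,K}$ converges for all $z>0$ to an analytic function. By Lemma 4 and (V2), $\Phi_K=\lim_{\delta\to0}D[\mathbb T]$ is analytic too. The two functions agree for large $z$, and hence everywhere. ∎

### 7.2 The Lower Bound

It remains to show that treating the strong bonds as short circuits was harmless.

**Lemma 6.** $\liminf_n\,(D_n-zR_{n,K})\ge\Phi_K-o(1)$ as $K\to\infty$.

*Proof.* Take $\delta=e^{-K/8}$, $\epsilon=e^{-K/2}$ and $L=e^{K/8}$. Call a blob of $\mathcal G$ *bad* if its degree or its $h_B$ exceeds $L$. Let $\mathcal G'$ be $\mathcal G$ without the bonds at bad blobs, and let $j$ be its optimal current in (8).

Extend $j$ to a lattice current $J$ that vanishes on the other non-strong bonds. Inside every blob $B$, choose $J$ so that

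$$(\operatorname{div}J)(x)=\frac1{bn^2}\Big[\frac{(\operatorname{div}j)_B}{m_B}+z(\bar x_B-x)\Big]\qquad(x\in B),$$

where $x$ also denotes the scaled first coordinate. These divergences sum to $(\operatorname{div}j)_B$. We can therefore route the current along a breadth-first spanning tree of $B$, chosen in a translation covariant way.

Insert $J$ in (8). Summation by parts adds $2zR_{n,K}$ to the linear term, and the divergence term adds $-zR_{n,K}$. The true resistances of the bonds of $\mathcal G'$ are no larger than the raised ones. Thus

$$D_n\ge zR_{n,K}+D[\mathcal G']-\Big\langle\sum_{e\text{ strong}}r_eJ_e^2\Big\rangle .$$

The total absolute source routed inside $B$ is at most $Q_B=2\sum_{e\ni B}|j_e|+zm_B\rho_B$. Hence $\sum_{e\subset B}J_e^2\le nh_BQ_B^2$.

The current $J$ does not depend on the values of the strong resistances. By (1), their conditional mean is at most $CKe^{-K}/n$. The last average is thus at most

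$$CKe^{-K}\Big[L^2\Big\langle\sum_ej_e^2\Big\rangle+\mathbb E_n[h\,m\,\rho^2]\Big].$$

The second term in the bracket is bounded by (16). For the first, all resistances in $\mathcal G'$ are at least $\epsilon$, and the dissipation of the optimal current is at most $D[\mathcal G']$. So $\langle\sum j_e^2\rangle\le e^{K/2}D[\mathcal G']$, and

$$D_n-zR_{n,K}\ge(1-CKe^{-K/4})\,D[\mathcal G']-CKe^{-K}. \tag{18}$$

By Lemma 3, every sequence of $n$ has a subsequence along which $\mathcal G$, with its bad blobs marked, converges to a stationary marking of $\mathbb T$. Let $\mathbb T'$ be $\mathbb T$ without the bonds at marked nodes. By (V3), $\liminf D[\mathcal G']\ge D[\mathbb T']$ along the subsequence.

Given its mass $m$, the root of $\mathbb T$ has a Poisson degree with mean at most $CmKe^{K/16}$. The mass has an exponential tail. Together with (16), this shows that the root is marked on an event of measure at most $\exp(-e^{cK})$, for large $K$.

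Let $f$ be the minimizer of (7) for $\mathbb T'$. Using it as a trial function for $\mathbb T$ gives

$$D[\mathbb T]-D[\mathbb T']\le\Big\langle\sum_{e\text{ deleted}}c_e(\xi_e+\nabla_ef)^2\Big\rangle .$$

The operator $z(z+\mathsf L)^{-1}$ is a contraction on $L^8$, so $\|f\|_8\le\|v\|_8/z$. On $\mathbb T$, each fixed moment of $1/m$, of the conductances, of the degree and of $\sum_{e\ni o}|\xi_e|$ is at most $e^{CK}$. This follows from the Poisson construction and the tails inherited from (16).

Hölder's inequality now bounds the difference by $e^{CK}\exp(-ce^{cK})$, which tends to zero. Lemma 4 gives $D[\mathbb T]=\Phi_K-o(1)$, and $\Phi_K=O(\ln K)$ by (14). Insert these estimates in (18). ∎

### 7.3 The Limit

Equations (14) and (17) and Lemmas 5 and 6 give, for every $z>0$,

$$\lim_{K\to\infty}\limsup_{n\to\infty}\Big|D_n(z)-z\big(R_{n,K}+\tfrac12\ln K\big)-F(z)\Big|=0. \tag{19}$$

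Set $\ell_n=D_n(1)-F(1)$. Subtracting $z$ times the expression at frequency $1$ proves (5) for positive $z$.

To find the growth of $\ell_n$, note that $R_{n,K}=\mathsf R(p_K)$ for a function $\mathsf R$ of the bond density alone, since the factors of $n$ cancel. For the box distribution of barriers, $p_K=p_c-K/n$ exactly. Comparing (19) for $K$ and $2K$ shows that

$$\mathsf R(p_c-\varepsilon)-\mathsf R(p_c-2\varepsilon)\to\tfrac12\ln2\qquad(\varepsilon\to0).$$

Summing over dyadic scales gives $\mathsf R(p_c-\varepsilon)\sim\frac12\ln(1/\varepsilon)$. For any of our barrier laws, (19) gives $\ell_n=\mathsf R(p_K)+O(1)$ at a fixed large $K$. Hence $\ell_n\sim\frac12\ln n$.

## 8 Results, $D(\omega)$

**Complex frequencies.** By (V2),

$$\frac{D_n(z)}z-D_n(1)=(1-z)\int\frac{1+\zeta}{z+\zeta}\,\mu_n(d\zeta),\qquad\mu_n(d\zeta)=\frac{\rho_n(d\zeta)}{(1+\zeta)^2}. \tag{20}$$

Convergence at $z=2$ bounds the total mass of $\mu_n$. The functions (20) are therefore locally bounded on $\mathbb C\setminus(-\infty,0]$, uniformly in $n$. Vitali's theorem completes the proof of parts (a) and (b).

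In the limit, $F(z)/z-F(1)$ has the form (20) with a finite measure $\mu$ on $[0,\infty]$. So $F(z)$ tends to the finite number $F(0)=\mu(\{0\})$ as $z\to0$ in the closed right half-plane.

**The plateau is positive.** Split the integral in (3) at $r=\lambda$. By (9), $\mathcal L\psi\le(3-\ln\lambda)\psi$. For $\lambda\ge\lambda_0=e^4$ this gives $\psi\ge2$ and $\psi^2\ge2z\lambda$.

By the Cauchy–Schwarz inequality, and by expanding $\int(\psi'-\psi/2\lambda)^2\ge0$,

$$\int_0^{\lambda_0}\psi'^2\ge\frac{\psi(\lambda_0)^2}{\lambda_0},\qquad\int_{\lambda_0}^\Lambda\psi'^2\ge-\frac{\psi(\lambda_0)^2}{2\lambda_0}+\int_{\lambda_0}^\Lambda\frac{\psi^2}{4\lambda^2}\,d\lambda .$$

Hence $F(z)\ge e^{-4}-\frac z4\ln(2z\lambda_0)$, and $F(0)\ge e^{-4}$.

**High frequencies.** Put $z=w^2e^w$ and $\chi_w(\lambda)=\psi(\lambda e^{-w})/w$. A dilation of $\lambda$ is absorbed by a dilation of $r$, so (3) and (4) become

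$$\tfrac12\chi_w^2+\chi_w+\frac1w\mathcal L\chi_w=\lambda,\qquad\frac{F(z)}z=\Theta(w)-\frac12\ln w,$$

where

$$\Theta(w)=\frac12\lim_{\Lambda\to\infty}\Big[\int_0^\Lambda\chi_w'^2\,d\lambda-\frac12\ln(2\Lambda)\Big].$$

In this paragraph all constants are absolute. The function $\chi_\infty=\sqrt{1+2\lambda}-1$ satisfies $|\mathcal L\chi_\infty|\le C\lambda$, by (9). The last part of Lemma 2 gives $\chi_w=\chi_\infty(1+O(1/w))$, and the equation then gives $|\mathcal L\chi_w|\le C\lambda$. A second application of the lemma yields, for large $w$ and $w'$,

$$|\chi_w-\chi_{w'}|\le C\eta\chi_\infty,\qquad\eta=|1/w-1/w'| .$$

The proof of (12) applies uniformly to $\chi_w$, with $z=1$. So the range $\lambda>\eta^{-8}$ contributes $O(\eta)$ to $\Theta(w)-\Theta(w')$. On the remaining range, integrate $(\chi_w-\chi_{w'})'(\chi_w+\chi_{w'})'$ by parts. Bernstein functions satisfy $\lambda\chi'\le\chi$ and $\lambda^2|\chi''|\le2\chi$, so

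$$|\Theta(w)-\Theta(w')|\le C\eta\ln(1/\eta).$$

Multiplying $z$ by a fixed $t>0$ changes $w$ by $\ln t+o(1)$, and therefore changes $\Theta$ by $O(w^{-2}\ln w)$. Since $w\sim\ln z$, we obtain

$$\ln\omega\,\Big[\frac{F(t\omega)}{t\omega}-\frac{F(\omega)}{\omega}\Big]\to-\frac12\ln t\qquad(\omega\to\infty).$$

As functions of $t$, the expressions on the left again have the form (20). By the same argument as there, the convergence holds at $t=i$. Taking imaginary parts proves part (c). ∎

For comparison, the three approximations of Section 3 have real parts proportional to $\omega/(\ln\omega)^k$ at high frequency, with $k=2$, $3$ and $1+2/D_f$ respectively.

## 9 Conclusions

In high dimensions the extreme disorder limit of the symmetric hopping model exists and is given by (3) and (4). The lattice and the barrier distribution affect the real part of $D$ only through the units of its two axes. Both units are proportional to $\beta^{-2}e^{-\beta E_c}$. On these lattices the theorem proves time-temperature superposition and universality, and replaces the fitted curve of [1] by an exact one.

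The result falls short of a complete solution in two respects.

- **Low dimensions.** The proof depends on the blob network being locally a tree. It says nothing about $d\le6$, and in particular it does not decide whether the three-dimensional fit in [1] reflects a fractal diffusion cluster.
- **The dc level.** We let $\beta\to\infty$ at fixed scaled frequency. Since $D_0\le\operatorname{Re}D(i\omega)$, the theorem gives $\limsup n^2D_0/\Gamma_c\le AF(0)$. We have not proved equality, which would require exchanging the limits $\beta\to\infty$ and $\omega\to0$.
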